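\documentclass[10pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\numberwithin{equation}{section}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\EE}{{\mathcal E}}
\newcommand{\GG}{{\mathcal G}}
\newcommand{\QQ}{{\mathcal Q}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Distortion elements in $\Diff^r(\R/\Z)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the distortion elements of the group of $C^r$ diffeomorphisms of the circle, for every $r=1,2,\dots,\infty$. For $r=1$ they are the maps without hyperbolic periodic points, and for $r\geq 2$ they are the maps with vanishing asymptotic variation. Thus every diffeomorphism with irrational rotation number is distorted in its own regularity class. To include $r=2$, we prove that the group of orientation preserving $C^2$ diffeomorphisms of the circle is perfect, a case left open by Mather.
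\end{abstract}

\maketitle

\section{Introduction}

If $S$ is a finite subset of a group and $g\in\langle S\rangle$, we write $|g|_S$ for the length of the shortest word in $S\cup S^{-1}$ representing $g$.

\begin{definition}
An element $f$ of a group $G$ is a \emph{distortion element} if, for some finite $S\subset G$, we have $f\in\langle S\rangle$ and $|f^n|_S=o(n)$.
\end{definition}

For $r\in\{1,2,\dots,\infty\}$, let $\Diff^r$ be the group of orientation preserving $C^r$ diffeomorphisms of $\R/\Z$, with the $C^r$ topology. Franks and Handel \cite{FH} asked whether irrational rotations are distortion elements. Calegari and Freedman \cite{CF} showed that they are in $\Diff^1$. Avila \cite{A} proved that every recurrent element of $\Diff^\infty$ is distorted, and Militon \cite{Mi} extended this to higher dimensions.

There are two known obstructions. A distortion element of $\Diff^1$ has no hyperbolic periodic point. For a distortion element of $\Diff^2$, the \emph{asymptotic variation}
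\[
V(f)=\lim_{n\to\infty}\frac1n\int_{\R/\Z}|D\log Df^n|
\]
of Navas \cite{N2} vanishes. It vanishes whenever the rotation number is irrational \cite{N2}. If $f$ has a fixed point, it vanishes exactly when $f$ is the time-one map of a $C^1$ vector field without hyperbolic zeros \cite{EN1}.

Eynard-Bontemps and Militon \cite{EM} proved that $V$ is the only obstruction in $\Diff^\infty$ for maps with a periodic point. For irrational rotation numbers, they reach the same conclusion assuming an unpublished result of Avila and Krikorian. In finite regularity, Eynard-Bontemps and Navas \cite{EN2} obtained distortion on the line with a loss of about half of the derivatives. Both papers leave the classification open for every finite $r$, including $r=1$. We show that there are no further obstructions.

\begin{thm}\label{main}
An element of $\Diff^1$ is a distortion element if and only if it has no hyperbolic periodic point. For $2\leq r\leq\infty$, an element $f\in\Diff^r$ is a distortion element of $\Diff^r$ if and only if $V(f)=0$.
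\end{thm}

In particular, for $2\leq r<r'$, a $C^{r'}$ circle diffeomorphism which is distorted in $\Diff^r$ is distorted in $\Diff^{r'}$. This answers a question of Navas \cite{N3} for the circle in this range. The proof does not use the result of Avila and Krikorian, even for $r=\infty$. Its algebraic part is the following version of \cite[Theorem 1.2]{A}.

\begin{thm}\label{code}
Let $1\leq r\leq\infty$. There are neighborhoods $U_n$ of the identity in $\Diff^r$ such that, for any sequence $h_n\in U_n$, there is a finite set $S\subset\Diff^r$ with $h_n\in\langle S\rangle$ for all $n$ and $|h_n|_S=O(\log n)$.
\end{thm}

The order $\log n$ is optimal, since balls in $\langle S\rangle$ grow at most exponentially.

The proofs in \cite{A,EM,EN2} produce commutators through KAM theory, which loses derivatives. We instead use Baire category, which only requires the group to be perfect. This is known for $r=\infty$ (Herman, Thurston \cite{T}) and for finite $r\neq2$ (Mather \cite{M}). The case $r=2$ has remained open since Mather's work; see the questions in \cite{EM}. We settle it in the Appendix, using the monotone expanders of Bourgain and Yehudayoff \cite{BY}.

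\begin{thm}\label{perfect}
The group $\Diff^2$ is perfect.
\end{thm}

By Epstein's theorem \cite{E}, it is therefore simple.

We borrow several ideas. Storing a sequence of maps on disjoint intervals and recovering it by commutators comes from \cite{CF,A}. Deducing distortion from good conjugates comes from \cite{EM}. So does the plan of \S\ref{rat}: zoom in at parabolic points, interpolate, and match transit times. Our way of carrying out this plan loses no derivatives.

We do not treat non-integer regularity. Avila's question, whether irrational rotations are distorted among real analytic diffeomorphisms, also remains open.

\section{Proof of Theorem \ref{code}}

Let $G=\Diff^r$. It is a connected Polish group, and it is perfect by \cite{M,T} and Theorem \ref{perfect}, whose proof is independent of the rest of the paper. We write $[a,b]=aba^{-1}b^{-1}$ and $R_t(x)=x+t$. An \emph{arc} is a non-dense interval of the circle. A map is \emph{supported} in a set if it is the identity outside that set.

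We will use \emph{fragmentation}. Let $\chi_1,\dots,\chi_k$ be a smooth partition of unity subordinate to a cover by open arcs. For $u$ near $\id$, put $u_i=\id+(\chi_1+\dots+\chi_i)(u-\id)$. Then $u$ is the product of the maps $u_{i-1}^{-1}u_i$, which are near $\id$ and supported in the given arcs. In particular, $G$ is generated by maps supported in short arcs.

Sequences in $G$ are multiplied termwise, and elements of $G$ are viewed as constant sequences. Let $\EE$ be the set of sequences $(x_n)$ such that $|x_n|_S=O(\log n)$ for some finite $S$. It is a group containing the constants.

We say that a statement holds for \emph{small} sequences if there are neighborhoods $U_n$ of $\id$ such that it holds whenever the $n$-th terms lie in $U_n$. Products, inverses, fragmentation and conjugation by a given constant preserve smallness: by continuity, the outputs lie in prescribed neighborhoods once the inputs lie in suitable smaller ones. We must show that small sequences belong to $\EE$.

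\begin{lemma}\label{comm}
Let $g\in G$. If $u,v$ are small sequences, then $[u,g]$ and $[u,v]$ belong to $\EE$.
\end{lemma}

\begin{proof}
Suppose first that $u$, $v$ and $g$ are supported in a given closed arc $I$. Take a closed arc $J$ containing $I$ in its interior, and $t\in G$ supported in $J$ with $t(I)\cap I=\emptyset$. Take two M\"obius maps playing ping-pong on four disjoint arcs outside $J$. List the elements $w_1,w_2,\dots$ of the free group they generate by increasing length. Then $w_n$ has length $O(\log n)$, and the arcs $w_n(J)$ are pairwise disjoint.

For small $u,v$, the products $F=\prod_nw_nu_nw_n^{-1}$ and $F'=\prod_nw_nv_nw_n^{-1}$ converge in $G$. The maps $F_n=w_n^{-1}Fw_n$ and $F_n'=w_n^{-1}F'w_n$ agree on $J$ with $u_n$ and $v_n$. Hence
\[
[u_n,g]=[F_n,g],\qquad [u_n,v_n]=[[F_n,t],F_n'].
\]
For the second identity, note that $[F_n,t]=u_n\cdot tu_n^{-1}t^{-1}$ and that the last factor is supported in $J\setminus I$. This proves the lemma in this case.

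In general, consider a product of small sequences. Exchanging two adjacent factors $x,y$ changes it, on the left, by the commutator
\begin{equation}\label{swap}
[pxp^{-1},pyp^{-1}],
\end{equation}
where $p$ is the product of the preceding factors. Suppose each factor is supported in a given arc of length less than $1/3$. Since $p$ is small, both entries of \eqref{swap} are then supported in one fixed closed arc, so \eqref{swap} belongs to $\EE$. Fragmenting $u$ and $v$ and reordering the factors of $[u,v]$ until they cancel, we get $[u,v]\in\EE$. It follows from \eqref{swap} that \emph{any} product of a given number of small sequences can be reordered at the cost of a left factor in $\EE$.

Since $[u,gh]=[u,g]\,g[u,h]g^{-1}$, we may assume that $g$ is supported in an arc of length less than $1/3$. Fragment $u=u^1\cdots u^k$ in arcs of length less than $1/3$. Then $[u,g]$ can be reordered into $\prod_i[u^i,g]$, which is in $\EE$ by the first case.
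\end{proof}

\begin{proof}[Proof of Theorem \ref{code}]
Let $\Phi_k:G^{2k}\to G$ be the product of $k$ commutators. Since $G$ is perfect, some $\Phi=\Phi_k$ has non-meager image. Since $G^{2k}$ has a countable basis, there is $z\in G^{2k}$ all of whose neighborhoods have non-meager image.

Let $W$ be an open neighborhood of $\id$. The set $A=\Phi(zW^{2k})$ is analytic, so it has the Baire property. By Pettis' theorem, $AA^{-1}$ is a neighborhood of $\id$ (see \cite[21.6 and 9.9]{K}). As $z$ does not depend on $W$, every small sequence can be written $\Phi(zu)\Phi(zv)^{-1}$, where $u$ and $v$ are $2k$-tuples of small sequences.

Now $\Phi(zu)\Phi(z)^{-1}$ is a product of conjugates by constants of the components $u^i$ and their inverses, each $u^i$ appearing once with each sign. After reordering, it becomes a product of sequences
\[
gu^ig^{-1}\cdot h(u^i)^{-1}h^{-1}=g[u^i,g^{-1}h]g^{-1}.
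\]
By Lemma \ref{comm}, $\Phi(zu)\in\EE$. The same holds for $\Phi(zv)$.
\end{proof}

\subsection{A criterion for distortion}

Theorem \ref{code} implies that \emph{every countable subset of $G$ lies in a finitely generated subgroup}. Indeed, time-one maps of smooth vector fields generate a dense subgroup of $G$: approximate the vector field of a smooth isotopy by one which is piecewise constant in time. Countably many such maps $\varphi_n$ suffice, and $\varphi_n$ has a root in $U_n$. So there is a dense finitely generated subgroup $\Gamma$. Any sequence in $G$ has the form $\gamma_nh_n$ with $\gamma_n\in\Gamma$ and $h_n\in U_n$, and the claim follows.

\begin{lemma}\label{crit}
Let $f\in G$, let $S_0\subset G$ be finite, and let $m\geq1$. Suppose that for every neighborhood $U$ of $\id$ and every $\eta>0$ there are $n\geq1$ and $u_1,\dots,u_m\in U$ such that some conjugate of $f^n$ is a word of length at most $\eta n$ in $S_0\cup\{u_1,\dots,u_m\}$. Then $f$ is a distortion element. In particular, this is so if a rotation is a limit of conjugates of $f$.
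\end{lemma}

\begin{proof}
For each $j\geq1$, apply the hypothesis with $\eta=1/j$ and $U=\bigcap_{i=1}^mU_{mj+i}$. There is a finite set $S$, containing $f$ and $S_0$, which generates all the conjugating maps and in which the maps $u_i$ of step $j$ have length $O(\log j)$. The stable length $\lim_n|g^n|_S/n$ is homogeneous, invariant under conjugation in $\langle S\rangle$, and at most $|g|_S$. So the stable length of $f$ is $O(\log j/j)$ for every $j$, and therefore zero.

For the last assertion, choose $n\geq1/\eta$ such that the $n$-th power of the rotation is in the interior of $U$. Then some conjugate of $f^n$ lies in $U$.
\end{proof}

\section{Proof of Theorem \ref{main}}

Write $c(f)=D\log Df$ and $g^*\psi=(\psi\circ g)\,Dg$, so that
\[
c(fg)=g^*c(f)+c(g).
\]
The functions $\|\log Df\|_\infty$ and $\int|c(f)|$ are subadditive and invariant under inversion. Hence the conditions in the theorem are necessary.

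For $r=1$, sufficiency follows from Lemma \ref{crit} and an averaging argument of Navas \cite{N1}, which we recall. If $f$ has no hyperbolic periodic point, then $\frac1n\log Df^n\to0$ uniformly. Indeed, either all invariant measures are carried by periodic points, or $f$ is uniquely ergodic and the uniform limit is a constant, which vanishes because $\int Df^n=1$. Take $h_n$ with $Dh_n$ proportional to $\exp(\frac1n\sum_{k<n}\log Df^k)$. Then $\log D(h_nfh_n^{-1})\circ h_n=\frac1n\log Df^n$, so a subsequence of $h_nfh_n^{-1}$ converges to a rotation.

From now on $r\geq2$, and $s$ is an arbitrary finite integer with $2\leq s\leq r$. All conjugacies will be $C^r$, and closeness will be measured in $C^s$. We need a standard distortion estimate.

\begin{lemma}\label{dist}
Let $g$ be a $C^s$ diffeomorphism, of the circle or between intervals, with $\|c(g)\|_{C^{s-2}}\leq B$. Let $K$ be a compact interval whose iterates $K_j=g^j(K)$, $j\leq n$, are defined and satisfy $\sum_{j<n}|K_j|\leq L$. Let $\xi_j:[0,1]\to K_j$ be the increasing affine maps, and $F_j=\xi_j^{-1}g^j\xi_0$. Then
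\begin{equation}\label{sum}
c(F_n)=\sum_{j<n}|K_j|\,\big(c(g)\circ\xi_jF_j\big)\,DF_j.
\end{equation}
Moreover, there is $C=C(s,B,L)$ such that $\|F_j\|_{C^s}\leq C$ and the $j$-th term of \eqref{sum} has $C^{s-2}$ norm at most $C|K_j|$.
\end{lemma}

\begin{proof}
The formula is the chain rule, and it gives $|\log DF_j|\leq BL$. Suppose the $F_j$ are bounded in $C^i$, with $1\leq i<s$. Then the $j$-th term is $O(|K_j|)$ in $C^{i-1}$. So the $c(F_j)$ are bounded in $C^{i-1}$, and the $F_j$ are bounded in $C^{i+1}$.
\end{proof}

\subsection{Irrational rotation number}

We will cut a conjugate of $f^n$ into far fewer than $n$ pieces, each a rescaled copy of one of five maps close to the identity. The next lemma says that each piece then costs a bounded number of letters.

Let $N\geq16$ be a power of $2$. If $w$ is a diffeomorphism of $\R$ supported in $[-1,2]$, let $w^{N,i}\in G$ be its copy under $x\mapsto(i+x)/N$. Fix a smooth $A\in G$ with $A(x)=x/2$ on $[-1/4,1/4]$. Let $R=R_{1/16}$ and $S_0=\{A,R\}$.

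\begin{lemma}\label{tree}
Any product $w_0^{N,0}w_1^{N,1}\cdots w_{N-1}^{N,N-1}$ is a word of length at most $5N$ in $S_0$ and the maps $w_i^{16,0}$.
\end{lemma}

\begin{proof}
For $M$ a power of $2$, call $\prod_{i<M}w_i^{16M,i}$ an $M$-block. It is supported in $[-1/16,1/8]$. Every $2M$-block has the form $AYRY'R^{-1}A^{-1}$, where $Y$ and $Y'$ are the $M$-blocks built from its two halves. By induction, an $M$-block has length at most $5M-4$. The full product is $Y_0RY_1R\cdots Y_{15}R$, where the $Y_i$ are $N/16$-blocks.
\end{proof}

Let $f$ have irrational rotation number $\alpha$, with convergents $p_k/q_k$. We use the same letter for a lift of $f$, and we keep only the $k$ with $q_k\alpha>p_k$. Put $m_k=f^{q_k}(0)-p_k>0$ and $\zeta(x)=m_kx$. Consider the commuting diffeomorphisms of $\R$, depending on $k$,
\[
P=\zeta^{-1}(f^{q_k}-p_k)\zeta,\qquad P'=\zeta^{-1}(f^{q_{k+1}}-p_{k+1})^{-1}\zeta.
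\]
By Denjoy's theorem, $f$ is topologically conjugate to $R_\alpha$, so $0<P'(0)<P(0)=1$. Herman proved that $Df^{q_k}\to1$ uniformly for every $C^2$ diffeomorphism with irrational rotation number (\cite[Chapter VII]{H}; see also \cite{NT}). Passing to a subsequence, we get $P\to x+1$ and $P'\to x+\beta$ in $C^1$ on compact sets, for some $\beta\in[0,1]$.

\begin{lemma}
This convergence holds in $C^s$ on compact sets.
\end{lemma}

\begin{proof}
Let $K$ be the image under $\zeta$ of a fixed compact interval. It is covered by boundedly many iterates of $[0,m_k]$, and any $q_{k+1}$ consecutive iterates of $[0,m_k]$ have disjoint interiors in the circle. So Lemma \ref{dist} applies, with bounded $L$, to $(g,n)=(f,q_k)$ and to $(g,n)=(f^{-1},q_{k+1})$. Also $\max_j|K_j|\to0$, because $f$ is conjugate to a rotation.

Thus $c(g)\circ\xi_jF_j$ is within $o(1)$ of a constant in $C^{s-2}$, uniformly in $j$. For $s=2$ this is the uniform continuity of $c(g)$, and each derivative brings a factor $|K_j|$. The $DF_j$ are bounded in $C^{s-1}$. By \eqref{sum}, $c(F_n)$ is within $o(1)$ in $C^{s-2}$ of a bounded subset of $C^{s-1}$. Hence $P$ and $P'$ are precompact in $C^s$ on compact sets.
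\end{proof}

We now build a coordinate. Let $k$ be large and $q=q_{k+1}$. Among the points $f^j(0)$, $0\leq j<q$, the successor of $f^j(0)$ on the circle is $f^{j'}(0)$, where $j'=j+q_k \bmod q$. Modulo $1$,
\[
f^{j'}\zeta=f^j\zeta E_j,\qquad
E_j=\begin{cases}P&\text{if }j+q_k<q,\\ P'P&\text{otherwise.}\end{cases}
\]
Let $N$ be the power of $2$ with $q\leq N<2q$. Choose $\ell_j\in\{1,2\}$ with sum $N$, and $i_j\in\Z/N\Z$ with $i_{j'}=i_j+\ell_j$.

For each of the four possible pairs $(E,\ell)$, choose a $C^r$ diffeomorphism $\psi$ of $\R$ with
\[
\psi(x)=x\ \text{ for }x\leq\tfrac13,\qquad \psi(x)=E(x-\ell)\ \text{ for }x\geq\ell-\tfrac13.
\]
Since $E$ converges to a translation by at least $1$, a fixed cutoff allows us to do this so that $\psi$ converges, in $C^s$ on compact sets, to a smooth diffeomorphism as $k\to\infty$. Let $\psi_j$ correspond to $(E_j,\ell_j)$. The formulas
\[
\Psi(i_j+x)=f^j\zeta\psi_j(x),\qquad-\tfrac13\leq x\leq\ell_j+\tfrac13,
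\]
agree on overlaps, and define a $C^r$ diffeomorphism $\Psi:\R/N\Z\to\R/\Z$.

Let $U$ and $\eta$ be as in Lemma \ref{crit}. Choose integers $a\geq0$ and $b\geq20/\eta$ such that $a-b\beta$ is very close to $0$, and then take $k$ very large. Put $n=aq_k+bq$ and $Z=P^aP'^{-b}$, so that $f^n\zeta=\zeta Z$ modulo $1$. On any given compact set, $Z$ is as $C^s$-close to $\id$ as we wish. The map $g=\Psi^{-1}f^n\Psi$ satisfies
\[
g(i_j+x)=i_j+\psi_j^{-1}Z\psi_j(x),\qquad-\tfrac14\leq x\leq\ell_j+\tfrac14.
\]
In particular, $g(i_j+x)=i_j+Z(x)$ for $|x|\leq1/4$ and every $j$.

Let $u=\id+\chi\cdot(Z-\id)$, where $\chi$ is a fixed cutoff supported in $[-1/4,1/4]$ and equal to $1$ on $[-1/8,1/8]$. Let $\hat u$ be the product of the translates of $u$ to the points $i_j$. Then $\hat u^{-1}g$ is the identity near each $i_j$. Up to translation, its restriction to $[i_j,i_j+\ell_j]$ depends only on $(E_j,\ell_j)$.

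After rescaling $\R/N\Z$ to $\R/\Z$, both $\hat u$ and $\hat u^{-1}g$ are therefore products as in Lemma \ref{tree}. Together they involve at most five nontrivial maps $w$, and our choices ensure that $w^{16,0}\in U$ for each of them. So a conjugate of $f^n$ has length at most $10N\leq20q\leq\eta n$. By Lemma \ref{crit} with $m=5$, $f$ is a distortion element.

\subsection{Rational rotation number}\label{rat}

Replacing $f$ by an iterate, we may assume that it has a fixed point. By Lemma \ref{crit}, it is enough to prove the following.

\begin{lemma}\label{reduc}
If $f\in\Diff^r$ has a fixed point and $V(f)=0$, then $\id$ is a $C^r$ limit of conjugates of $f$.
\end{lemma}

We first recall the charts of Szekeres \cite{S}. Let $g$ be a $C^r$ diffeomorphism of $[p,q]$ with $g>\id$ in the interior and $Dg(p)=1$. If $K\subset(p,q)$ is a compact interval covered by $M$ fundamental domains, then $\sum_{j\geq n}|g^{-j}(K)|\leq M(g^{-n}(\max K)-p)$. By Lemma \ref{dist}, $c(g^{-n})$ converges to some $\omega$, and
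\begin{equation}\label{tail}
\|\omega-c(g^{-n})\|_{C^{s-2}(K)}\leq C\,(g^{-n}(\max K)-p).
\end{equation}
Here $C$ depends only on $s$, $K$, $M$, $q-p$ and $\|c(g^{-1})\|_{C^{s-2}}$.

We have $g^*\omega+c(g)=\omega$. So any increasing $\tau$ with $c(\tau)=\omega$ conjugates $g$ to an affine map, whose slope is $\lim Dg(g^{-n}x)=1$. Normalizing, we get a $C^r$ diffeomorphism $\tau:(p,q)\to\R$, unique up to an additive constant, with
\[
c(\tau)=\lim_{n\to\infty} c(g^{-n}),\qquad\tau\circ g=\tau+1.
\]
We call it the \emph{chart of $g$ at $p$}. Near $p$ it depends only on the germ of $g$, and it is natural under affine changes of coordinate. If $Dg(q)=1$, the chart at $q$ is defined in the same way using $\lim c(g^n)$.

Now let $f$ be as in Lemma \ref{reduc}. At a fixed point $p$ we have $|\log Df(p)|\leq V(f)$, so $Df(p)=1$. A \emph{gap} is a component of the complement of the set of fixed points. If $\Delta$ is a fundamental domain in a gap, then
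\[
\int|c(f^n)|\geq\sum_{k=0}^{n-1}\int_{f^{-k}\Delta}|c(f^n)|=\sum_{k=0}^{n-1}\int_\Delta|c(f^{n-k})-c(f^{-k})|.
\]
Dividing by $n$ and using $V(f)=0$, we see that $\lim c(f^n)=\lim c(f^{-n})$ on $\Delta$. So, as in \cite{EN1}, one map $\tau$ is the chart of $f$ at both ends of the gap.

Let $p$ be an end of a gap $J$. Use the coordinate $x=\lambda\,|\cdot-p|$ on $J$, and let $d(x)$ be the absolute value of the displacement of $f$ in this coordinate. We call the end \emph{$(\delta,\lambda)$-tame} if, for some $0<\rho\leq\min(\delta,\lambda|J|/3)$,
\[
|D^jd|\leq\delta\rho^{s-j}\quad\text{on }[0,\rho],\qquad0\leq j\leq s.
\]
Since $Df(p)=1$, every end is $(\delta,\lambda)$-tame for all large $\lambda$.

\begin{lemma}\label{gap}
For every $\eps>0$ and $0<\ell\leq1$, there is $\delta>0$ with the following property. If the ends of a gap $J=(p,q)$ are $(\delta,\lambda_p)$-tame and $(\delta,\lambda_q)$-tame, then there is a $C^r$ diffeomorphism $H:[p,q]\to[0,\ell]$, affine with slopes $\lambda_p$ and $\lambda_q$ near the ends, such that $\|HfH^{-1}-\id\|_{C^s}\leq\eps$.
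\end{lemma}

\begin{proof}
After a reflection, we may assume that $f>\id$ on $J$. Let $X=\kappa x^s(\ell-x)^s$, let $g$ be its time-one map on $[0,\ell]$, and let $T$ be a primitive of $1/X$. Since $c(T)-c(g^n)=-(DX\circ g^n)/X\to0$ as $n\to\pm\infty$, $T$ is the chart of $g$ at both ends.

Fix a smooth $0\leq\vartheta\leq1$ supported in $[2\ell/5,3\ell/5]$ and equal to $1$ on some interval. Fix $\kappa>0$ so small that the time-one maps of $(1-t\vartheta)X$, $0\leq t\leq1$, are $\eps'$-close to $\id$ in $C^s$, where $\eps'$ is much smaller than $\eps$ and $\ell$. Then $|D^j(g-\id)|\leq\eps'x^{s-j}$ for $j\leq s$. Also, $g(x)-x\geq\kappa'x^s$ on $[0,\ell/2]$ for some $\kappa'>0$.

Let $f_L$ be $f$ in the coordinate $\lambda_p(\cdot-p)$, and let $\rho$ be given by tameness. Take a fixed cutoff $0\leq\chi\leq1$, equal to $1$ on $[0,1/4]$ and to $0$ on $[1/2,\infty)$, and put
\[
g_L(x)=\chi(x/\rho)f_L(x)+(1-\chi(x/\rho))g(x).
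\]
This is a diffeomorphism of $[0,\ell]$ without interior fixed points, and $\|g_L-\id\|_{C^s}=O(\delta+\eps')\leq\eps$. Let $\sigma_L$ be its chart at $0$, normalized so that $\sigma_L(x)=\tau(p+x/\lambda_p)$ for $x\leq\rho/4$. Define $g_R$ and $\sigma_R$ in the same way at the end $\ell$, using $f$ near $q$. Let $a_L$ and $a_R$ be the values of $\sigma_L-T$ and $\sigma_R-T$ at $\ell/2$.

We claim that, uniformly as $\delta\to0$,
\begin{equation}\label{close}
\sigma_L-T-a_L\to0,\quad\sigma_R-T-a_R\to0\quad\text{in }C^s(K),\quad K=[\tfrac{\ell}{10},\tfrac{9\ell}{10}].
\end{equation}
Indeed, $g_L=g$ on $[\delta,\ell]$. So for each fixed $n$ we have $g_L^{-n}=g^{-n}$ on $K$ once $\delta$ is small. The constant in \eqref{tail} is uniform, and hence $c(\sigma_L)\to c(T)$ in $C^{s-2}(K)$. Both $\sigma_L$ and $T$ increase by $1$ over a fundamental domain of $g$ in $K$, and \eqref{close} follows for $\sigma_L$. The case of $\sigma_R$ is the same.

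Next we claim that $a_L\leq a_R$ for small $\delta$. On $[\rho/4,\rho]$ we have $g_L\geq f_L$, because $\kappa'(\rho/4)^s\geq\delta\rho^s$. So the $g_L$-orbit of $\rho/4$ passes $\rho/2$ no later than the $f_L$-orbit does. It then passes $\ell/2$ within $C\rho^{1-s}$ further steps, with $C$ independent of $\delta$ and $\rho$. By that time, the $f_L$-orbit is still below $\rho/2+(C\rho^{1-s}+1)\delta\rho^s<\rho$. Thus $\sigma_L(\ell/2)\leq\tau(p+\rho/\lambda_p)\leq\tau(\frac{p+q}2)$. The same argument with backward orbits gives $\sigma_R(\ell/2)\geq\tau(\frac{p+q}2)$, proving the claim.

Consequently, for some $t\in[0,1)$, there is a primitive $T_t$ of $1/((1-t\vartheta)X)$ which equals $T+a_L$ to the left of $2\ell/5$ and $T+a_R$ to the right of $3\ell/5$. Define $\sigma$ to be
\[
\sigma_L\text{ on }(0,\tfrac{\ell}{5}],\qquad T_t\text{ on }[\tfrac{3\ell}{10},\tfrac{7\ell}{10}],\qquad\sigma_R\text{ on }[\tfrac{4\ell}{5},\ell),
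\]
and interpolate with fixed cutoffs in between. By \eqref{close}, $\sigma:(0,\ell)\to\R$ is a $C^r$ diffeomorphism for small $\delta$.

The map $\sigma^{-1}(\sigma+1)$ equals $g_L$ on $(0,\ell/6]$ and $g_R$ on $[5\ell/6,\ell)$. On $[\ell/3,2\ell/3]$ it is the time-one map of $(1-t\vartheta)X$. On the two remaining intervals it is $C^s$-close to $g$, by \eqref{close}. So it is $\eps$-close to $\id$, and $H=\sigma^{-1}\tau$ has the required properties.
\end{proof}

\begin{proof}[Proof of Lemma \ref{reduc}]
Fix $s$ and $\eps$. If there are finitely many fixed points, apply Lemma \ref{gap} to every gap $J$, with $\ell=|J|$ and one large slope at all ends. The maps $H$ glue to the required conjugacy.

Otherwise, let $Y$ be the compact set of non-isolated fixed points. By Rolle's theorem, $f-\id$ and its first $s$ derivatives vanish on $Y$. So $f$ is $\eps$-close to $\id$ in $C^s$ on the $\eta$-neighborhood of $Y$, for some $\eta>0$. Let $I_1,\dots,I_M$ be the components of the complement of $Y$ of length at least $\eta$. If there are none, we are done. Let $\delta$ be given by Lemma \ref{gap} for $\eps$ and $\ell=1/M$.

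Let $a$ be an end of some $I_i$, say the left one. We claim that $I_i$ contains gaps whose left end is $(\delta,1)$-tame and arbitrarily close, or equal, to $a$. If $a$ is the left end of a gap, this follows from Taylor's formula. If not, the fixed points of $I_i$ near $a$ form a sequence $x_1>x_2>\cdots$ converging to $a$. For infinitely many $n$, the gap $(x_{n+1},x_n)$ is at least as long as all later ones. Call its length $3\rho$. The interval $[x_{n+s},x_n]$ has length at most $3s\rho$ and contains $s+1$ fixed points. By Rolle's theorem, on this interval
\[
|D^j(f-\id)|\leq(3s\rho)^{s-j}\sup_{[a,x_n]}|D^sf|,\qquad0\leq j\leq s.
\]
The supremum tends to $0$, which proves the claim.

In each $I_i$, choose in this way a first and a last gap (possibly the same), whose outer ends are within $\eta$ of the ends of $I_i$. Finitely many gaps lie between them. Apply Lemma \ref{gap} to the first and last gaps with $\ell=1/M$, and to each intermediate gap $J$ with $\ell=|J|$. Use slope $1$ at the outer ends, and one sufficiently large slope at all the other ends.

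Extending by isometries on the rest of the circle, we obtain a $C^r$ diffeomorphism onto a circle of length between $1$ and $3$. It conjugates $f$ to a map which is $\eps$-close to $\id$ in $C^s$. Rescaling the length to $1$ multiplies this distance by at most $3^s$.
\end{proof}

This completes the proof of Theorem \ref{main}.

\appendix

\section{Proof of Theorem \ref{perfect}}

Here $G=\Diff^2$. We will show that a map near the identity can be made four times smaller by a bounded number of operations which preserve its class in $G/[G,G]$. We will also show that such operations can be repeated infinitely often.

For $x\in G$, put
\[
\nu(x)=\|c(x)\|_\infty,\qquad\|x\|=\nu(x)+\max_y\dist(x(y),y).
\]
We call $\|x\|$ the \emph{size} of $x$. Near $\id$ it is comparable to the $C^2$ distance to $\id$. We have $\int c(x)=0$ and $|\log Dx|\leq\nu(x)$. By the chain rule, if $\sum\|x_i\|\leq1$, then $\|x_i^{-1}\|\leq e\|x_i\|$ and
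\begin{equation}\label{prod}
\nu(x_1\cdots x_k)\leq e\sum\nu(x_i),\qquad\|x_1\cdots x_k\|\leq e\sum\|x_i\|.
\end{equation}

Below, $C$ denotes absolute constants. Let $a$ be smooth, $x$ near $\id$, and $y=a^{-1}xa$. Then $y-\id$ is $O(\|x\|)$ in $C^1$, and $c(y)=a^*c(x)+c(a)-y^*c(a)$. Hence $\|y\|\leq C_a\|x\|$. If $\|c(a)\|_{C^1}\leq\eps\leq1/2$, we get more precisely
\begin{equation}\label{conj}
\|y\|\leq C\|x\|,\qquad\|c(y)-c(x)\circ a\|_\infty\leq C\eps\|x\|.
\end{equation}

Let $\Lambda$ be the group of sequences $x=(x_n)_{n\geq0}$ with $\|x_n\|=O(4^{-n})$. For $x\in\Lambda$, the limit $\Pi(x)=\lim x_n\cdots x_1x_0$ exists in $G$, because the series $\sum_n(x_{n-1}\cdots x_0)^*c(x_n)$ converges uniformly. Let $\phi(x)$ be the class of $\Pi(x)$ in $G/[G,G]$, which we write additively. The next lemma is a form of the classical infinite repetition trick.

\begin{lemma}\label{hom}
The map $\phi:\Lambda\to G/[G,G]$ is a homomorphism.
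\end{lemma}

\begin{proof}
For $x\in\Lambda$, let $t_n=\lim_kx_k\cdots x_n$. Then $t\in\Lambda$, $t_0=\Pi(x)$, and $t=t'x$, where $t'_n=t_{n+1}$.

First consider the subgroup $\Lambda_I$ of sequences supported in a closed arc $I$. Choose a smooth $A\in G$ such that the arcs $A^n(I)$, $n\geq0$, are disjoint and converge to a fixed point near which $A$ is affine with slope $1/2$. For $x\in\Lambda_I$ we have $\|A^nx_nA^{-n}\|=O(2^{-n})$. So $\Sigma(x)=\prod_nA^nx_nA^{-n}$ defines a homomorphism $\Lambda_I\to G$. Now
\[
\Sigma(t')\Sigma(x)=\Sigma(t)=t_0\cdot A\Sigma(t')A^{-1},
\]
so $\phi(x)$ is the class of $\Sigma(x)$. Thus $\phi$ is a homomorphism on $\Lambda_I$.

Next let $x\in\Lambda$ and $y\in\Lambda_I$. Using $x_{n-1}\cdots x_0=t_n^{-1}t_0$, we find
\[
\Pi(xy)=\Pi(tyt^{-1})\,\Pi(x).
\]
Let $J$ be a larger arc. Cutting off $t_n-\id$, we find $\tilde t\in\Lambda_J$ with $\tilde t_n=t_n$ on $I$ for all large $n$. The sequences $tyt^{-1}$ and $\tilde ty\tilde t^{-1}$ differ only by conjugations of finitely many terms. Hence $\phi(tyt^{-1})=\phi(\tilde ty\tilde t^{-1})=\phi(y)$, and so $\phi(xy)=\phi(x)+\phi(y)$. By fragmentation, the subgroups $\Lambda_I$ generate $\Lambda$.
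\end{proof}

Given $\GG\subset G$, a \emph{$\GG$-rearrangement} of $f$ is obtained by writing $f$ as a product, replacing each factor $x$ by $a^{-1}xa$ for some $a\in\GG\cup\{\id\}$, and multiplying the results in any order.

\begin{lemma}\label{step}
There are a finite set $\GG$ of smooth diffeomorphisms and constants $k,C_0,\delta_0>0$ with the following property. If $\|f\|\leq\delta\leq\delta_0$, then a map $f'$ with $\|f'\|\leq\delta/4$ can be obtained from $f$ by two successive $\GG$-rearrangements, followed by composition with a rotation. Each rearrangement has at most $k$ factors, and the factors and the rotation have size at most $C_0\delta$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{perfect}]
Let $\|f_0\|\leq\delta_0$, and define $f_{n+1}=f_n'$ by applying Lemma \ref{step} with $\delta=4^{-n}\delta_0$. The $f_n$, the intermediate maps, the factors and the rotations all form sequences in $\Lambda$.

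A rearrangement follows one of finitely many patterns, given by the number of factors, the conjugating maps and the final order. Split each sequence as a finite product according to the pattern used at time $n$, with $\id$ at the other times. The homomorphism $\phi$ has abelian target and is invariant under conjugation by smooth constants. Hence the rearrangements do not change $\phi$. Also, $\phi$ vanishes on sequences of rotations, since rotations lie in the perfect group $\mathrm{PSL}_2(\R)$.

Therefore $\phi((f_n))=\phi((f_{n+1}))$. But $\Pi((f_n))=\Pi((f_{n+1}))f_0$, so $f_0\in[G,G]$. Thus $[G,G]$ contains a neighborhood of $\id$, and $G$ is connected.
\end{proof}

\subsection{Expansion}

Identify the circle with the projective line, so that $\mathrm{SO}(2)$ acts by rotations. For $g\in\mathrm{SL}_2(\R)$ and $\psi\in L^2(\R/\Z)$, let $\pi(g)\psi=(Dg^{-1})^{1/2}\,\psi\circ g^{-1}$. We use the restricted spectral gap of Bourgain and Yehudayoff \cite{BY}, in the form given by Boutonnet, Ioana and Salehi Golsefidy \cite[Corollary C]{BIS}.

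\begin{thm}\label{by}
Every neighborhood of the identity in $\mathrm{SL}_2(\R)$ contains a finite set $T$ such that the operator $B=\frac1{2|T|}\sum_{g\in T}(\pi(g)+\pi(g^{-1}))$ has norm at most $1/2$ on the orthogonal complement of some finite dimensional subspace.
\end{thm}

\begin{lemma}\label{exp}
For every $0<\eps\leq1/2$ there are smooth $a_1,\dots,a_m\in G$, not necessarily distinct, such that $\|c(a_i)\|_{C^1}\leq\eps$ and
\[
\Big\|\frac1m\sum_i\psi\circ a_i-\int\psi\Big\|_2\leq\eps\|\psi\|_2\qquad\text{for all }\psi\in L^2.
\]
\end{lemma}

\begin{proof}
Fix $j$ with $2^{-j}\leq\eps/4$. The operator $B^j$ is the sum of an operator of norm at most $\eps/4$ and one of finite rank. If the neighborhood in Theorem \ref{by} is small, then the products $g$ occurring in $B^j$ satisfy $\|c(g^{-1})\|_{C^1}\leq\eps$, and dropping the weights $(Dg^{-1})^{1/2}$ changes $B^j$ by at most $\eps/4$. This gives an average $B_0$ of composition operators, which is within $\eps/2$ of a finite rank operator.

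Let $E_n$ be the average over the rotations by multiples of $1/n$, and let $E\psi=\int\psi$. The orthogonal projections $E_n-E$ tend strongly to $0$. So $B_0E_n-E=B_0(E_n-E)$ has norm at most $\eps$ for large $n$. Composing with a rotation on the left does not change $c$, so $B_0E_n$ is the required average.
\end{proof}

These maps can spread out a sparse family of arcs without cutting any of them, however different their lengths are.

\begin{lemma}\label{spread}
Let $a_i$ be as in Lemma \ref{exp}, and let $\QQ$ be a finite family of disjoint open arcs of total length $\theta$. There are weights $p_{Q,i}\geq0$, with $\sum_ip_{Q,i}=1$ for each $Q\in\QQ$, such that
\[
\sum_{Q,i}p_{Q,i}\mathbf 1_{a_i^{-1}(Q)}\leq64(\theta+\eps^2)\quad\text{everywhere}.
\]
\end{lemma}

\begin{proof}
The arcs $a_i^{-1}(Q)$ generate a finite partition of the circle. By the minimax theorem, it suffices to show that for every probability measure $\mu$,
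\[
\sum_Qm_Q\leq64(\theta+\eps^2),\qquad\text{where }m_Q=\min_i\mu(a_i^{-1}(Q)).
\]
The arcs with $m_Q\leq64|Q|$ contribute at most $64\theta$. Call the others \emph{heavy}. Note that $\sum_Qm_Q\leq1$.

Enlarge each heavy $Q$ to a closed arc of length $m_Q/64$. Whenever two of the enlarged arcs meet, replace them by one closed arc which contains both and whose length is the sum of their lengths. This process ends with disjoint arcs $J$, whose union $W$ has measure $\frac1{64}\sum_{\text{heavy}}m_Q$. Each $J$ contains heavy arcs whose $m_Q$ add up to $64|J|$. Since $1/2\leq Da_i\leq2$, for every $i$ we have
\[
\mu(a_i^{-1}(J))\geq64|J|\geq32|a_i^{-1}(J)|.
\]

Let $\Omega$ be the union of all the arcs $a_i^{-1}(J)$. A minimal subcover has multiplicity at most $2$, so $|\Omega|\leq1/16$. The function $h=\frac1m\sum_i\mathbf 1_W\circ a_i$ vanishes outside $\Omega$. By the Cauchy--Schwarz inequality and Lemma \ref{exp},
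\[
\tfrac12|W|\leq\int h\leq\tfrac14\|h\|_2\leq\tfrac14\big(|W|+\eps|W|^{1/2}\big).
\]
Thus $|W|\leq\eps^2$, and the heavy arcs contribute at most $64\eps^2$.
\end{proof}

\subsection{Proof of Lemma \ref{step}}

Let $\eps>0$ be a small constant, to be fixed at the end. Let $\GG=\{a_1,\dots,a_m\}$ be given by Lemma \ref{exp}, and fix an integer $L\geq\max(m,1/\eps)$. The constants $C$ below do not depend on $\eps$, $m$ or $L$. We take $\delta_0$ small enough for \eqref{prod} and \eqref{conj} to apply throughout.

Any $x$ near $\id$ can be \emph{split} as $x=z_L\cdots z_1$ with $\|z_l\|\leq C\|x\|/L$. To do this, put $x_t=\id+t(x-\id)$ and
\[
z_l=x_{l/L}\,x_{(l-1)/L}^{-1}=\id+\tfrac1L(x-\id)\circ x_{(l-1)/L}^{-1}.
\]
The $z_l$ fix every point fixed by $x$, and they have the $2$-jet of the identity wherever $x$ does.

\smallskip
\emph{First rearrangement: cancellation in $L^2$.}
Split $f=z_L\cdots z_1$. Starting from $g_0=\id$, we set $g_l=y_lg_{l-1}$, where $y_l=a_i^{-1}z_la_i$ for an index $i$ chosen at step $l$. Whatever the choices, $\|g_l\|\leq C\delta$ and
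\[
c(g_l)=c(g_{l-1})+g_{l-1}^*c(y_l).
\]
Since $\int c(z_l)=0$, Lemma \ref{exp} and \eqref{conj} show that the average of $c(y_l)$ over $i$ has $L^2$ norm at most $C\eps\delta/L$. The operator $g_{l-1}^*$ has norm at most $C$ on $L^2$. Expanding the square and averaging over $i$, we find an index for which
\[
\|c(g_l)\|_2^2\leq\|c(g_{l-1})\|_2^2+C\delta^2(\eps/L+1/L^2).
\]
So $g=g_L$ satisfies $\|g\|\leq C\delta$ and $\|D^2g\|_2\leq C\eps^{1/2}\delta$.

\smallskip
\emph{A Calder\'on--Zygmund decomposition.}
Put $\eta=\eps^{1/4}$. Let $O$ be the union of the open intervals on which the average of $|D^2g|$ exceeds $\eta\delta$. By the maximal inequality, $|O|\leq C\eta$. Outside $O$ we have $|D^2g|\leq\eta\delta$. On each component of $O$, the average of $|D^2g|$ is at most $\eta\delta$, since otherwise the component could be enlarged.

Let $\QQ$ be the family of components which meet the compact set $\{|D^2g|\geq2\eta\delta\}$. It is finite. On each $Q\in\QQ$, replace $g$ by the polynomial of degree at most $5$ with the same $2$-jets at the ends of $Q$. Call the resulting $C^2$ map $\bar g$.

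If we subtract the tangent line of $g$ at the left end of $Q$, the prescribed derivatives of order $j=0,1,2$ at both ends are at most $\eta\delta|Q|^{2-j}$. By rescaling, $|D^2\bar g|\leq C\eta\delta$ on $Q$. The same bound holds outside the arcs of $\QQ$. Hence $\bar g\in G$, and $g=\bar gb$ with
\[
\nu(\bar g)\leq C\eta\delta,\qquad\|\bar g\|\leq C\delta,\qquad\|b\|\leq C\delta.
\]
The map $b$ is supported in the union of the arcs $Q\in\QQ$, and it has the $2$-jet of the identity at their ends.

\smallskip
\emph{Second rearrangement: spreading.}
Split $b=b_L\cdots b_1$. Each $b_l$ is the product of commuting $C^2$ maps $b_{l,Q}$, supported in the arcs $Q\in\QQ$, of size at most $C\delta/L$.

Take the weights of Lemma \ref{spread}. Since $\sum_i\lfloor2Lp_{Q,i}\rfloor\geq2L-m\geq L$, we can choose indices $i(l,Q)$, $1\leq l\leq L$, so that for each $Q$ the value $i$ is used at most $2Lp_{Q,i}$ times. The arcs $a_{i(l,Q)}^{-1}(Q)$ then cover each point at most $M$ times, where $M\leq C\eta L$.

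Color the pairs $(l,Q)$ with at most $2M$ colors, so that pairs of the same color have disjoint arcs $a_{i(l,Q)}^{-1}(Q)$. To do this, give separate colors to the arcs containing $0$, and color the others greedily from left to right.

Let $b_{l,i,\gamma}$ be the product of the $b_{l,Q}$ for which $i(l,Q)=i$ and $(l,Q)$ has color $\gamma$. Then $b_l=\prod_{i,\gamma}b_{l,i,\gamma}$ and $\|b_{l,i,\gamma}\|\leq C\delta/L$. The number of triples $(l,i,\gamma)$ is bounded independently of $f$. Put
\[
b'=\prod_\gamma\Big(\prod_{l,i}a_i^{-1}b_{l,i,\gamma}\,a_i\Big).
\]
For a fixed color, the factors are supported in disjoint sets. By \eqref{conj}, their product has size at most $C\delta/L$. By \eqref{prod}, $\|b'\|\leq CM\delta/L\leq C\eta\delta$.

Thus $\bar gb'$ is a $\GG$-rearrangement of $g$ with boundedly many factors of size at most $C\delta$, and $\nu(\bar gb')\leq C\eta\delta$. Compose it with a rotation, of size at most $C\delta$, to get a map $f'$ fixing $0$. Then
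\[
\|f'\|\leq C\nu(f')\leq C\eps^{1/4}\delta.
\]
It remains to fix $\eps$ so that $C\eps^{1/4}\leq1/4$. \qed

\end{document}
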